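\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\hl}{\widehat{\ell}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\codim}{\operatorname{codim}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Trisecant lines and quadratic normality]{Trisecant lines and \\ the quadratic case of Zak's normality conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

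\begin{abstract}
We prove that every smooth complex subvariety of $\PP^r$ of dimension greater than $3(r-1)/4$ is quadratically normal. This settles the quadratic case of Zak's conjecture on higher normality, in every codimension and with the conjectured bound. In the same range, we show that the quadrics containing a nondegenerate smooth variety cut out a normal complete intersection, which is the union of its trisecant lines. The proof integrates first-order quadrics along trisecant lines to global equations.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Let $X\subseteq\PP^r$ be a smooth irreducible complex projective variety of dimension $n$ and codimension $e$, with normal bundle $N$. It is called \textbf{$k$-normal} if the restriction map
\[H^0(\PP^r,\OO_{\PP^r}(k))\lra H^0(X,\OO_X(k))\]
is surjective. Hartshorne's conjecture \cite{Ha} predicts that $X$ is a complete intersection when $n>2e$, and hence $k$-normal for every $k$. Zak \cite{Z} proved that $X$ is $1$-normal when $n>2(e-1)$. The expected continuation of his theorem is the following statement, which is the normality part of a vanishing conjecture of Zak, see \cite{DP}.

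\begin{conjecture}\label{conj:Zak}
If $n>(k+1)(e-1)$, then $X$ is $k$-normal.
\end{conjecture}

\noindent The first case beyond Zak's theorem is quadratic normality, which is also the subject of \cite[Problem~12]{Sch}. In codimension two, it was proved for $r\ge10$ by Ein \cite{E2} and by Peternell, Le Potier, and Schneider \cite{PLS}, and bounds for all $k$ were given by Ran \cite{R1} and by Alzati and Ottaviani \cite{AO}. In arbitrary codimension, Brandigi \cite{Br} proved quadratic normality when $n\ge 6e+4$ and $c_e(N(-2))\ne0$. Her second hypothesis makes the trisecant lines fill $\PP^r$, so it excludes every variety lying on a quadric. More is known if one restricts the equations or the degree of $X$, see \cite{IR,Fe}. We prove Conjecture~\ref{conj:Zak} for $k=2$ with no additional hypothesis.

\begin{theorem}\label{thm:normal}
If $n>3(e-1)$, or equivalently $4n>3(r-1)$, then $X$ is $2$-normal.
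\end{theorem}

\noindent Following an idea of Ran \cite{R1}, we extend sections along multisecant lines. The difficulty is that these lines need not fill $\PP^r$, and the variety they do fill could a priori be very singular. Call a line a \textbf{trisecant} if it contains a subscheme of $X$ of length three; lines contained in $X$ are included. Every trisecant lies on every quadric containing $X$. Our second theorem says that there is no further constraint on their union.

\begin{theorem}\label{thm:trisecant}
Assume that $X$ is nondegenerate, $e\ge2$, and $n>3(e-1)$. Let $I_2$ be the space of quadrics containing $X$, and let $Y\subseteq\PP^r$ be the scheme they define. Then $Y$ is a normal irreducible complete intersection of codimension $\dim I_2$, it is smooth along $X$, and it is the union of the trisecants of $X$.
\end{theorem}

\noindent In particular, $X$ lies on at most $e$ independent quadrics, and if it lies on none, then its trisecants fill $\PP^r$. Gruson and Peskine \cite[Conjecture~5.7(1)]{GP} conjectured that the latter implication holds whenever $n-3(e-1)$ exceeds a constant $\phi(3)$. Theorem~\ref{thm:trisecant} proves this with the constant $0$, one more than the value $-1$ that they propose. We do not prove Conjecture~\ref{conj:Zak} for $k\ge3$. For such $k$, Proposition~\ref{prop:extension} gives it when the $(k+1)$-secant lines fill $\PP^r$, improving the bound of \cite[Theorem~1.1]{Br}, which is quadratic in $k$.

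Here is the plan of the proof of Theorem~\ref{thm:trisecant}. If a family of trisecants fills a variety of codimension $g>0$, then its members carry $g$ independent \emph{first-order quadrics}. These behave like the differentials, along the line, of quadrics containing $X$. The members through a general point give sections of $N^*(2)$ over a projective variety of dimension at least $e+1$. A vanishing argument then produces as many sections over a projective variety of dimension at least $2e-1$. There Barth's theorem forces them to come from quadrics.

\begin{example}\label{ex:sharp}
Both theorems can fail when $n=3(e-1)$. The Palatini threefold in $\PP^5$ is not $2$-normal, see \cite{DMS}. The Segre variety $\PP^1\times\PP^2\subseteq\PP^5$ has codimension $2$ and lies on $3$ independent quadrics, and the Grassmannian $\mathrm{Gr}(2,5)\subseteq\PP^9$ has codimension $3$ and lies on $5$.
\end{example}

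\section{Preliminaries}\label{sec:prelim}
\subsection{Notation and Conventions}
In Sections~\ref{sec:prelim} and~\ref{sec:trisecant}, $X$ is nondegenerate and
\[e\ge2,\qquad n\ge 3e-2.\]
Varieties are irreducible, and parameter spaces carry their reduced structure unless they are defined as schemes. We regard $\PP^r$ as the space of lines in $V=\CC^{r+1}$, and use the same letter for a point and a vector representing it. A hat denotes an affine cone, and $H$ is the hyperplane class or any of its pullbacks.

We write $T_x\subseteq\PP^r$ for the embedded tangent space at $x\in X$, and $\II_x\colon\hT_x\times\hT_x\to V/\hT_x$ for the second fundamental form. The bundle $N^*(1)$ is the subbundle of $V^*\otimes\OO_X$ with fibers $\hT_x^\perp$. A quadric $q\in I_2$ gives a section $dq$ of $N^*(2)$.

A linear form $\eta\in V^*$ is \textbf{tangent along} a subscheme of $X$ if its restriction to that subscheme is a section of $N^*(1)$. For the subscheme of length two supported at $x$ and spanning a line $\langle x,y\rangle\subseteq T_x$, this means that
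\[\eta(\hT_x)=0\quad\text{and}\quad\eta\circ\II_x(y,-)=0.\]
We use the following classical results, stated under our standing assumptions.

\begin{theorem}\label{thm:classical}\leavevmode
\begin{enumerate}
\item \textup{(Zak \cite[Chapter~I]{Z})} A hyperplane is tangent to $X$ along a set of dimension at most $e-1$.
\item \textup{(Zak \cite[Chapter~II]{Z})} The secant variety of $X$ is $\PP^r$.
\item \textup{(Landman, see \cite{E1})} If a general tangent hyperplane is tangent along a set of dimension $\delta>0$, then $n-\delta$ is even.
\item \textup{(Barth \cite{Ba})} The map $H^i(\PP^r,\QQ)\to H^i(X,\QQ)$ is an isomorphism for $i\le n-e$.
\end{enumerate}
\end{theorem}

\subsection{Families of secant lines}\label{sec:secants}
Let $S_m$ be the projective algebraic set of tuples $t=(\ell,x_1,\dots,x_m)$, where $\ell$ is a line and $x_1+\cdots+x_m$ is a divisor on $\ell$ that is a subscheme of $X$. Fiber products of $S_m$ over $X$ are taken using $x_1$. The space $S_2$ is the blow-up of $X\times X$ along the diagonal, so it is smooth over $X$ with irreducible fibers of dimension $n$.

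For a variety $T\to S_m$, let $\pi\colon L_T\to T$ be the family of lines, $\mu\colon L_T\to\PP^r$ the evaluation map, and $D\subseteq L_T$ the divisor $x_1+\cdots+x_m$. The pullbacks of $e$ local equations of $X$ are divisible by a local equation of $D$, and the quotients define $T\times_{S_m}S_{m+1}\subseteq L_T$. Hence
\begin{equation}\label{eq:expected}
\text{every component of }T\times_{S_m}S_{m+1}\text{ has dimension at least }\dim T-(e-1).
\end{equation}
In particular, every component of $S_m$ has dimension at least $2n-(m-2)(e-1)$ for $m\ge2$.

\begin{lemma}\label{lem:fh}
Let $\sigma\colon\Sigma\to X$ be a morphism from a variety, let $T=\Sigma\times_XS_2$, and let $\theta\in H^0(\Sigma,\sigma^*N^*(2))$. There is a section $f_\theta$ of $\mu^*\OO(2)$ on $L_T$ which vanishes on $D$ and has the following property. On each line $\ell$ of the family with $x_1\ne x_2$, the differential of $f_\theta|_\ell$ at $x_1$ is the restriction of $\theta$ to $\ell$.
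\end{lemma}
\begin{proof}
Pull back $\mu^*\mathcal{I}_X\to\OO(-D)$ along the section $x_1\colon T\to L_T$. After twisting, this sends $\theta$ to a section of $x_1^*(\mu^*\OO(2)(-D))$. The line bundle $\mu^*\OO(2)(-D)$ is trivial on the fibers of $\pi$, so the section extends uniquely to $L_T$.
\end{proof}

\subsection{Dimension bounds for tangencies}
Let $W$ be the set of triples $(w,[\eta],x)$ for which there is $(\ell,x,x')\in S_2$ such that $w\in\ell$ and the nonzero form $\eta$ is tangent along $x+x'$. Let $\Theta\subseteq X\times X$ be the set of pairs with a common tangent hyperplane. Both sets are closed. For a subset $A\subseteq X\times X$, we write $A_y=\{x:(x,y)\in A\}$.

\begin{lemma}\label{lem:tangency}
We have $\dim W\le n+2e-2$ and $\dim\Theta\le 2n-e-1$. If $y\in X$ is general and $(y,[\eta],x)\in W$, then $x\in\Theta_y$.
\end{lemma}
\begin{proof}
We argue as in Terracini's lemma. Take any irreducible family of tuples $(\ell,x,x',[\eta],w)$ as in the definition of $W$, and choose local lifts to $V$ near a general member. If $x\ne x'$, then $w=ax+bx'$, and $dw$ takes values in $\hT_x+\hT_{x'}$. If $x=x'$ on the whole family, then $dw\equiv\II_x(w,dx)$ modulo $\hT_x$. In both cases $\eta(dw)=0$. By generic smoothness, $(w,[\eta])$ lies in the conormal variety of the variety swept out by $w$. A conormal variety has dimension $r-1$, so Theorem~\ref{thm:classical}(1) gives
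\[\dim W\le(r-1)+(e-1)=n+2e-2.\]
Now apply the same observation to the components of the set of tuples with $w\in X$ that dominate $X$. It shows that $\eta$ is tangent to $X$ at $w$ when $w\in X$ is general. This proves the last assertion.

Since the conormal variety of $X$ is irreducible of dimension $r-1$, we also have $\dim\Theta\le n+2e-2\le 2n-e$. If $\dim\Theta=2n-e$, then $n=3e-2$ and a general tangent hyperplane is tangent along a set of dimension $e-1>0$. As $n-(e-1)$ is then odd, this contradicts Theorem~\ref{thm:classical}(3).
\end{proof}

Consider the scheme
\[R=\{(x,y)\in X\times X: y\in T_x\},\]
defined as the zero scheme of the natural section of the rank $e$ bundle $N(-1)\boxtimes\OO_X(1)$. At a point of $R$, the differential of this section is
\begin{equation}\label{eq:dR}
(\dot x,\dot y)\longmapsto\dot y-\II_x(y,\dot x)\in V/\hT_x.
\end{equation}
Outside $\Theta$, the derivative in $y$ alone is surjective. Every component of $R$ has dimension at least $2n-e>\dim\Theta$. Therefore $R$ is a generically smooth local complete intersection of pure dimension $2n-e$. In particular, it is reduced. Moreover, each of its components dominates $X$ via $x$.

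Let $X'\subsetneq X$ be the closed set of points $y$ with $\dim R_y>n-e$. For $a\ge1$, define the constructible set
\[X_a=\{y\in X:\dim(R_y\setminus X')\ge n-e+a\}\subseteq X'.\]

\begin{lemma}\label{lem:semismall}
We have $\dim X_a\le n-2a$ whenever $X_a\neq\emptyset$. Every component of $R$ dominates $X$ via $y$.
\end{lemma}
\begin{proof}
Let $y\in X_a$, and let $x$ lie on a component of $R_y\setminus X'$ of dimension at least $n-e+a$. By (\ref{eq:dR}), the map $\II_x(y,-)$ has rank at most $e-a$. So the forms $\eta$ tangent along the divisor $2x$ of the line $\langle x,y\rangle$ form a space of dimension at least $a$. Choose such an $[\eta]$ and a point $w\neq x$ of the line. The triple $(w,[\eta],x)\in W$ determines the line. It also determines $y$ up to finitely many choices, since the line is not contained in $X'$. Hence
\[\dim X_a+(n-e+a)+(a-1)+1\le n+2e-2,\]
and $\dim X_a\le3e-2-2a\le n-2a$.

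A general point of any component of $R$ has $x\notin X'$. If the image of that component under $y$ had codimension $a\ge1$, then its general point would lie in $X_a$, contrary to the bound just proved.
\end{proof}

\section{The trisecant variety}\label{sec:trisecant}
If the trisecants cover $\PP^r$, then $I_2=0$ and Theorem~\ref{thm:trisecant} holds. \emph{In this section, we assume that they do not cover $\PP^r$.}

We begin by showing that sections of $N^*(2)$ over a large enough variety come from quadrics. The point is the connectedness of a family of secant lines. For $\Sigma=X$, this connectedness is a case of a theorem of Lopez and Ran \cite{LR}. The use of Barth's theorem to force intersections goes back to \cite{R1}.

\begin{lemma}\label{lem:integrate}
Let $\Sigma$ be a projective variety of dimension at least $2e-2$, and let $\sigma\colon\Sigma\to X$ be generically finite onto its image. Then $q\mapsto\sigma^*dq$ is an isomorphism
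\[I_2\lra H^0(\Sigma,\sigma^*N^*(2)).\]
\end{lemma}
\begin{proof}
Sections inject under pullback to a resolution, so we may assume that $\Sigma$ is smooth. Let $L=L_T$ for $T=\Sigma\times_XS_2$. The projection $\rho\colon L\to\Sigma$ is smooth and projective of relative dimension $n+1$. Let $z\in\PP^r$ be general. A line through $z$ is determined by any of its points on $X$, and meets $X$ in a scheme of length at most two. Thus $\rho$ is injective on $\mu^{-1}(z)$.

Consider the class $\rho_*\mu^*[z]\in H^{2e-2}(\Sigma,\QQ)$. For $\Sigma=X$, it is the class of a nonzero effective cycle by Theorem~\ref{thm:classical}(2). Since $2e-2\le n-e$, Theorem~\ref{thm:classical}(4) shows that it equals $\alpha H^{e-1}$ with $\alpha>0$. By base change,
\[\rho_*\mu^*[z]=\alpha H^{e-1}\]
for our given $\Sigma$ as well. This class is nonzero, so $\mu$ is surjective.

Let $\Gamma_1,\dots,\Gamma_p$ be the connected components of the smooth fiber $\mu^{-1}(z)$. They are general fibers of the Stein factorization of $\mu$, so they are homologous in $L$. The subvarieties $\rho(\Gamma_i)$ are therefore pairwise disjoint, and each has class $(\alpha/p)H^{e-1}$. But $H^{2e-2}\ne0$ on $\Sigma$, so $p=1$. It follows that $\mu_*\OO_L=\OO_{\PP^r}$.

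Given a section $\theta$ of $\sigma^*N^*(2)$, we can now write $f_\theta=\mu^*q$ for a quadric $q$. Since $f_\theta$ vanishes on the section $x_2$, which dominates $X$, we have $q\in I_2$. At any point of $\Sigma$, with image $x_1\in X$, the linear form $dq-\theta$ vanishes on every secant line through $x_1$. It thus vanishes on $X$, and so it is zero. This proves surjectivity. If $\sigma^*dq=0$, then $\mu^*q=f_{\sigma^*dq}=0$, and $q=0$.
\end{proof}

\begin{lemma}\label{lem:Y}
The scheme $Y$ is a normal irreducible complete intersection of codimension $\dim I_2$, and it is smooth along $X$.
\end{lemma}
\begin{proof}
If $q\in I_2$ and $dq$ vanishes at a point of $X$, then it vanishes on a subvariety of dimension at least $n-e\ge2e-2$, and $q=0$ by Lemma~\ref{lem:integrate}. Hence $\dim I_2\le e$, and $Y$ is smooth of codimension $\dim I_2$ along $X$. Every component of $Y$ has dimension at least $n\ge e$, so it meets $X$. As $X$ is irreducible, $Y$ has only one component, and it is a complete intersection. Its singular locus misses $X$, so it has dimension at most $e-1\le n-2$. Serre's criterion shows that $Y$ is normal.
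\end{proof}

Let $R^+$ be the union of the components of $R$ whose general point $(x,y)$ spans a line not contained in $X$. The next lemma deals with the remaining components.

\begin{lemma}\label{lem:lines}
Assume that $Y\ne X$, and let $x\in X$ be general. Then every irreducible projective curve $\Gamma\subseteq X\cap T_x$ with $x\notin\Gamma$ contains a point $y$ such that $(x,y)\in R^+$.
\end{lemma}
\begin{proof}
Suppose not. Then for every $y\in\Gamma$, the line $\ell=\langle x,y\rangle$ lies in $X$, and near $(x,y)$ the support of $R$ is the set of pairs spanning a line in $X$. Lines in $X$ through the general point $x$ are free. So this set of pairs is smooth at $(x,y)$, of dimension $-K_X\cdot\ell+n-1$. Since $R$ is reduced of pure dimension $2n-e$, it is smooth at $(x,y)$, and
\[-K_X\cdot\ell=n-e+1,\qquad\deg N|_\ell=2e.\]
The bundle $N(-1)$ is globally generated. If $N|_\ell$ had a summand $\OO(1)$, some $\eta\ne0$ would be tangent along $\ell$. It would annihilate the image of (\ref{eq:dR}), contradicting the smoothness of $R$. Hence $E=N^*(2)$ is trivial on $\ell$.

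By Theorem~\ref{thm:classical}(4), we get $c_1(E)=0$ in rational cohomology. Also $c_2(E)=\gamma H^2$ for some $\gamma\in\QQ$. For $e\ge3$ this follows from the same theorem, and for $e=2$ from the self-intersection formula $c_2(N)=(\deg X)H^2$.

Let $\pi\colon S\to C$ be a nonconstant family of lines in $X$ over a smooth projective curve, with $E$ trivial on the general fiber. Then $\pi_*E(-1)=0$, and $R^1\pi_*E(-1)$ is supported exactly at the fibers on which $E$ is not trivial. Since $\chi(S,\OO_S(-H))=0$, Riemann--Roch gives
\begin{equation}\label{eq:jumping}
\operatorname{length}R^1\pi_*E(-1)=\gamma\,(H^2\cdot S),\qquad\text{where }H^2\cdot S>0.
\end{equation}
Applying this to the lines joining $x$ to $\Gamma$, we find $\gamma=0$.

Let $M$ be the component of the space of lines in $X$ through $x$ which contains these lines. It has dimension $n-e-1$. Any two points of $M$ lie on an irreducible curve, so (\ref{eq:jumping}) shows that $E$ is trivial on every line of $M$. On the universal line over $M$, the bundle $E$ is therefore a pullback from $M$. It is trivial on the section given by $x$, so it is trivial. The universal line has dimension $n-e\ge2e-2$ and maps birationally onto its image. Lemma~\ref{lem:integrate} gives $\dim I_2=e$, and Lemma~\ref{lem:Y} gives $Y=X$, a contradiction.
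\end{proof}

We next describe the infinitesimal geometry of trisecants; compare \cite{GP,R2} for families of secant lines that fill the ambient space. Let $t=(\ell,x_1,x_2,x_3)\in S_3$ and $D=x_1+x_2+x_3$. A \textbf{first-order quadric} at $t$ is a linear map $h\colon\hl\to\hl^\perp\subseteq V^*$ which, viewed as a section of $V^*\otimes\OO_\ell(1)$, restricts on $D$ to a section of $N^*(2)|_D$. When the $x_i$ are distinct, the condition is simply $h(x_i)\in\hT_{x_i}^\perp$. Put
\[K(t)=\{\text{first-order quadrics at }t\},\qquad B(t)=\{\eta\in V^*\text{ tangent along }x_2+x_3\}.\]
Both are the fiberwise kernels of maps of vector bundles on $S_3$. Let $S_3(y)$ be the fiber of $x_1\colon S_3\to X$ over $y$.

\begin{lemma}\label{lem:poles}
Let $T\to S_3$ be a normal variety whose lines all pass through a point $p$, where either $p\notin X$ or $x_1=p$ on all of $T$.
\begin{enumerate}
\item If $B(t)=0$, then $h\mapsto h(p)$ is injective on $K(t)$.
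\item Let $t\mapsto h_t\in K(t)$ be a rational family on $T$ such that $h_t(p)\in V^*$ is constant. Then it is regular on the open set where $B(t)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $h(p)=0$, then $h=\lambda\otimes\eta$, where $\lambda$ is an equation of $p$ on $\ell$. The form $\eta$ is tangent along $D$ if $p\notin X$, and along $D-x_1$ if $p=x_1$. In either case $\eta\in B(t)$, which proves (1). Suppose that $h_t$ has a pole along a prime divisor. At a general point $t$ of this divisor, its leading coefficient is a nonzero element of $K(t)$ vanishing at $p$. So $B(t)\ne0$ along the divisor, and (2) follows from normality.
\end{proof}

\begin{lemma}\label{lem:local}\leavevmode
\begin{enumerate}
\item For any $y\in X$, the set $\{t\in S_3(y):\dim B(t)\le b\}$ has dimension at most $n-e+1+b$.
\end{enumerate}
Assume now that $t\in S_3$ has three distinct points and that $B(t)=0$.
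\begin{enumerate}
\setcounter{enumi}{1}
\item The space $S_3(x_1)$ is smooth of dimension $n-e+1$ at $t$. If $\eta\in\hT_{x_1}^\perp$ vanishes on all the lines of $S_3(x_1)$ near $t$, then $\eta=h(x_1)$ for some $h\in K(t)$.
\item Let $F$ be a component of $S_3$ containing $t$, let $Z=\mu(L_F)$, and let $w\in\ell\setminus X$. If $\zeta\in V^*$ vanishes on the embedded tangent space of $Z$ at $w$, then $\zeta=h(w)$ for some $h\in K(t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Up to projective equivalence, there are finitely many triples $(p_1,p_2,p_3)$ of points of $\PP^1$, distinct or not. Fix one. It suffices to bound the dimension of the scheme of linear embeddings $\CC^2\to V$ which send the vector $p_1$ to the vector $y$ and the divisor $p_1+p_2+p_3$ into $X$. A tangent vector has the form $\lambda\otimes v$, where $\lambda(p_1)=0$ and $v\in V$ maps to zero in $N(-1)|_{x_2+x_3}$. If $x_2\ne x_3$, this says that $v\in\hT_{x_2}\cap\hT_{x_3}$. If $x_2=x_3$, it says that $v\in\hT_{x_2}$ and $\II_{x_2}(\hl,v)=0$. In both cases, these vectors form a space of dimension $n-e+1+\dim B(t)$.

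For the rest of the proof, write $\hT_i=\hT_{x_i}$ and choose vectors with $x_1=x_2+x_3$. The condition $B(t)=0$ means that $\hT_2+\hT_3=V$.

(2) Near $t$, the space $S_3(x_1)$ is identified with $\widehat X\cap(x_1-\widehat X)$ near $x_2$. This intersection is transverse, with tangent space $\hT_2\cap\hT_3$. The form $\eta$ vanishes on it, so $\eta=\eta_2+\eta_3$ with $\eta_i\in\hT_i^\perp$. As $\eta$ vanishes on $\ell$, so do $\eta_2$ and $\eta_3$. Set $h(x_2)=\eta_2$ and $h(x_3)=\eta_3$.

(3) The scheme $\{(v_2,v_3):v_2,v_3,v_2+v_3\in\widehat X\}$ is smooth at $(x_2,x_3)$, with tangent space
\[\mathcal{T}=\{(v_2,v_3):v_2\in\hT_2,\ v_3\in\hT_3,\ v_2+v_3\in\hT_1\}.\]
It is locally a $\CC^*$-bundle over $S_3$, so $F$ is the only component of $S_3$ through $t$. Write $w=ax_2+bx_3$, where $ab(a-b)\ne0$. The form $\zeta$ vanishes on $\ell$, and $\zeta(av_2+bv_3)=0$ on $\mathcal{T}$. Hence there are $\eta_i\in\hT_i^\perp$ with
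\[a\zeta=\eta_1+\eta_2,\qquad b\zeta=\eta_1+\eta_3.\]
The first equation gives $\eta_1(x_2)=0$, so all the $\eta_i$ vanish on $\ell$. Set $h(x_2)=b\eta_2$ and $h(x_3)=-a\eta_3$. Then $h(x_1)=(a-b)\eta_1$, so $h\in K(t)$, and $h(w)=ab(a-b)\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trisecant}]
By Lemma~\ref{lem:Y}, it remains to show that the trisecants cover $Y$. If $Y=X$, then $X$ is an intersection of $e\le n-1$ quadrics, and it is covered by lines. Assume that $Y\ne X$.

Each $X\cap T_x$ has dimension at least $n-e\ge2$, so $R^+\ne\emptyset$ by Lemma~\ref{lem:lines}. Away from the diagonal, the map
\[\iota(x,y)=(\langle x,y\rangle,y,x,x)\]
identifies $R$ with the locus $x_1\ne x_2=x_3$ of $S_3$. Let $F$ be a component of $S_3$ containing the image of a component of $R^+$. By (\ref{eq:expected}), we have $\dim F\ge2n-e+1>\dim R$. So a general member of $F$ has three distinct points, and its line is not contained in $X$. By Lemma~\ref{lem:semismall}, the map $x_1\colon F\to X$ is surjective.

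Let $Z=\mu(L_F)\subseteq Y$, and let $g\ge1$ be its codimension in $\PP^r$. Since $Y$ is irreducible of codimension $\dim I_2$, it suffices to prove that
\begin{equation}\label{eq:goal}
\dim I_2\ge g.
\end{equation}
Fix a general point $w\in Z$, so that $w\notin X$. Let $\Sigma\subseteq F$ be a component of the set of members whose line passes through $w$. The map $x_1\colon\Sigma\to X$ is finite, and
\[s:=\dim\Sigma=\dim F+1-(r-g)\ge n-2e+2+g\ge e+g.\]
By the theorem on fiber dimensions, we may assume that
\begin{equation}\label{eq:general}
\codim(A\cap\Sigma,\Sigma)\ge\codim(A,F)
\end{equation}
for any finite collection of constructible sets $A\subseteq F$ specified independently of $w$. In particular, a general $t\in\Sigma$ has three distinct points, and $x_1(t)$ is a general point of $X$.

\smallskip
\noindent\emph{Step 1: sections of $N^*(2)$ over $\Sigma$.}
Since $w$ is general in $Z$, Lemma~\ref{lem:tangency} shows that the fiber of $W$ over $w$ has dimension at most
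\[n+2e-2-(r-g)=e+g-2\le s-2.\]
The pairs $(t,[\eta])$ with $t\in\Sigma$ and $\eta\in B(t)$ map to this fiber by $(t,[\eta])\mapsto(w,[\eta],x_2)$, with finite fibers. Therefore
\begin{equation}\label{eq:small}
\codim\big(\{t\in\Sigma:\dim B(t)\ge b\},\Sigma\big)\ge b+1\quad\text{for all }b\ge1.
\end{equation}
Replace $\Sigma$ by its normalization, which does not affect these codimensions. Let $U\subseteq V^*$ be the $g$-dimensional space of forms vanishing on the embedded tangent space of $Z$ at $w$. For $\zeta\in U$ and general $t\in\Sigma$, Lemmas~\ref{lem:local}(3) and~\ref{lem:poles}(1) give a unique $h_{\zeta,t}\in K(t)$ with $h_{\zeta,t}(w)=\zeta$. By Lemma~\ref{lem:poles}(2) and (\ref{eq:small}), this rational family is regular in codimension one, hence everywhere. Evaluation at $x_1$ gives sections
\[\theta_\zeta\in H^0(\Sigma,x_1^*N^*(2)).\]
For general $t$, the linear map $\zeta\mapsto\theta_\zeta(t)$ is injective, by Lemma~\ref{lem:poles}(1) with $p=x_1(t)$. If $s\ge2e-2$, then Lemma~\ref{lem:integrate} proves (\ref{eq:goal}). We may therefore assume that $x_1(\Sigma)\ne X$.

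\smallskip
\noindent\emph{Step 2: tangent lines meeting $\Sigma$.}
Let $x\in X$ be general. Then $x\notin x_1(\Sigma)$, and $x_1(\Sigma)\cap T_x$ contains a curve because $s\ge e+1$. By Lemma~\ref{lem:lines}, there are a component $R_1$ of $R^+$ and a component $Q$ of
\[\{(t,x)\in\Sigma\times X:(x,x_1(t))\in R_1\}\]
such that $Q$ dominates $X$ via $x$. The displayed set is a fiber product of $\Sigma$ and $R_1$ over the smooth variety $X$, so $\dim Q\ge s+n-e$.

We claim that $Q$ also dominates $\Sigma$. Suppose that its image has codimension $a\ge1$, and let $t$ be a general point of this image. A general point of $Q$ has $x\notin X'$, so $x_1(t)\in X_a$. By (\ref{eq:small}), we have $\dim B(t)\le a-1$. Thus $t$ lies in
\[A_a=\{t\in F:x_1(t)\in X_a,\ \dim B(t)\le a-1\}.\]
Lemmas~\ref{lem:semismall} and~\ref{lem:local}(1) give
\[\dim A_a\le(n-2a)+(n-e+a)\le\dim F-a-1.\]
This contradicts (\ref{eq:general}) and proves the claim.

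\smallskip
\noindent\emph{Step 3: vanishing on a second family of trisecants.}
Let $T=\Sigma\times_XS_2$. We regard $\Sigma\times_XS_3$ as a closed subset of $L_T$, on which $\mu$ is the third point $x_3$ of the factor $S_3$. The map $\iota$ sends a dense open subset of $Q$ into $\Sigma\times_XS_3$. Let $Q'$ be the closure of its image, and let $G$ be a component of $\Sigma\times_XS_3$ containing $Q'$. Then $G$ dominates $\Sigma$, and $\dim G\ge s+n-e+1$ by (\ref{eq:expected}).

For $\zeta\in U$, let $f_\zeta$ be the section attached to $\theta_\zeta$ by Lemma~\ref{lem:fh}. It vanishes on $Q'$, where $x_3=x_2$. Let $G\to\overline G\to X$ be the Stein factorization of $x_3$. The restriction $f_\zeta|_G$ is a section of $x_3^*\OO(2)$, so it is pulled back from $\overline G$. Now $\overline G$ is irreducible and finite over $X$, and $Q'$ maps onto $X$. Hence $Q'$ maps onto $\overline G$, and
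\begin{equation}\label{eq:vanishing}
f_\zeta|_G=0\quad\text{for all }\zeta\in U.
\end{equation}

Fix a general $t\in\Sigma$, and put $y=x_1(t)$, a general point of $X$. Let $C\subseteq S_3(y)$ be a component of the fiber of $G$ over $t$. Then $\dim C\ge n-e+1$. We check that a general member of $C$ has three distinct points on a line not contained in $X$. The pairs of $R_1$ that lie on the diagonal or span a line in $X$ form a set of dimension less than $2n-e$. Its fiber over $y$ has dimension less than $n-e$, so it cannot contain the fiber of $Q$ over $t$. Thus the open conditions $\ell\not\subseteq X$, $x_2\ne x_1$, and $x_3\ne x_1$ hold at some point of $G$, and hence at a general point of $C$. Finally, $x_2\ne x_3$ there because $\dim R_y=n-e<\dim C$.

By (\ref{eq:vanishing}), the quadratic form $f_\zeta$ has three distinct zeros on a general line of $C$, so it vanishes on that line. Its differential at $y$ vanishes too. We conclude that the $g$-dimensional space
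\[U'=\{\theta_\zeta(t):\zeta\in U\}\subseteq\hT_y^\perp\]
consists of forms vanishing on every line of $C$.

\smallskip
\noindent\emph{Step 4: sections of $N^*(2)$ over a larger variety.}
The maps $x_2,x_3\colon C\to X$ are generically finite onto their images. By Lemma~\ref{lem:tangency},
\begin{equation}\label{eq:Theta}
\dim\Theta_y\le n-e-1\le\dim C-2,
\end{equation}
and $B(u)=0$ for every $u\in C$ with $x_2(u)\notin\Theta_y$. In particular, Lemma~\ref{lem:local}(2) applies at a general $u\in C$, and $C$ contains a neighborhood of $u$ in $S_3(y)$. So for every $\eta\in U'$, there is a unique $h_{\eta,u}\in K(u)$ with $h_{\eta,u}(y)=\eta$.

Let $\widetilde C$ be the normalization of $C$, and let $\widetilde C\to\overline C\to X$ be the Stein factorization of $x_2$. The first map is birational, and $\overline C$ is normal. Evaluating $h_{\eta,u}$ at $x_2$ gives a rational section of the pullback of $N^*(2)$ to $\overline C$. By Lemma~\ref{lem:poles}(2), it is regular outside the preimage of $\Theta_y$. This preimage has codimension at least two in $\overline C$ by (\ref{eq:Theta}), so the section is regular. We obtain a linear map
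\[U'\lra H^0(\overline C,x_2^*N^*(2)).\]
If $\eta\ne0$ were in its kernel, then for general $u$ the map $h_{\eta,u}$ would have image $\CC\eta$ and kernel $\CC x_2$. The form $\eta$ would be tangent at both $y$ and $x_3(u)$, so $x_3(C)\subseteq\Theta_y$, contrary to (\ref{eq:Theta}). The map is therefore injective. Since $\dim\overline C\ge n-e+1\ge2e-1$, Lemma~\ref{lem:integrate} gives (\ref{eq:goal}).
\end{proof}

\section{Quadratic normality}\label{sec:normal}
We now extend sections from $X$ to its trisecant variety. The argument works in every degree, and it uses only the dimension bound (\ref{eq:expected}), which holds for every smooth $X$.

\begin{lemma}\label{lem:interpolation}
Let $k\ge1$, assume that $n>(k+1)(e-1)$, and let $\varphi\in H^0(X,\OO_X(k))$. For every $(\ell,x_1,\dots,x_{k+2})\in S_{k+2}$, the restriction of $\varphi$ to $x_1+\cdots+x_{k+2}$ extends to a section of $\OO_\ell(k)$.
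\end{lemma}
\begin{proof}
Let $T$ be a component of $S_{k+2}$. The obstruction is the image $\psi$ of $\varphi|_D$ in the line bundle
\[\mathcal{M}=\operatorname{coker}\big(\pi_*\mu^*\OO(k)\lra\pi_*(\mu^*\OO(k)|_D)\big)\]
on $T$. If all the lines of $T$ lie in $X$, then $\psi=0$. Otherwise, take a general $t\in T$ and a point $z\notin X$ on its line. By (\ref{eq:expected}),
\[\dim L_T\ge2n+1-k(e-1)>r.\]
Hence $t$ lies on an irreducible projective curve $C\subseteq T$ whose lines all pass through $z$.

Projection from $z$ gives a nonconstant map $C\to\PP^{r-1}$. Let $\mathcal{A}$ be the pullback of $\OO(1)$, and let $u$ be a linear form with $u(z)\ne0$. Since $D$ has degree $k+2$ and avoids $z$, over $C$ we have
\[\pi_*\mu^*\OO(k)=\bigoplus_{i=0}^{k}\mathcal{A}^{k-i}u^i\quad\text{and}\quad\pi_*(\mu^*\OO(k)|_D)=\bigoplus_{i=0}^{k+1}\mathcal{A}^{k-i}u^i.\]
So $\mathcal{M}|_C=\mathcal{A}^{-1}$ has negative degree, and $\psi(t)=0$. As $t$ is general, $\psi=0$.
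\end{proof}

\begin{proposition}\label{prop:extension}
Let $k\ge1$, and assume that $n>(k+1)(e-1)$. If the union of the lines of $S_{k+1}$ is a normal variety $Z$ containing $X$, then $H^0(Z,\OO_Z(k))\to H^0(X,\OO_X(k))$ is surjective.
\end{proposition}
\begin{proof}
Choose a component $F$ of $S_{k+1}$ with $\mu(L_F)=Z$, and let $\varphi\in H^0(X,\OO_X(k))$. The divisor $D\subseteq L_F$ has degree $k+1$ over $F$. So there is a unique section $\Phi$ of $\mu^*\OO(k)$ on $L_F$ which agrees with $\varphi$ on $D$. At a point $(t,x)$ of $\mu^{-1}(X)\setminus D$, the section $\Phi$ also agrees with $\varphi$, by Lemma~\ref{lem:interpolation} applied to $x_1+\cdots+x_{k+1}+x$.

Let $L_F\to Z'\to Z$ be the Stein factorization. The section $\Phi$ descends to $Z'$. Set
\[\overline\Phi=\frac{1}{\deg(Z'/Z)}\operatorname{Tr}_{Z'/Z}(\Phi).\]
Since $Z$ is normal, this is a regular section of $\OO_Z(k)$. On the normalization of $Z$ in a Galois closure of $\CC(Z')/\CC(Z)$, it is the average of the conjugates of $\Phi$. Its value at $x\in X$ is therefore an average of values of $\Phi$ at points over $x$. All these values equal $\varphi(x)$, so $\overline\Phi|_X=\varphi$.
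\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
Replacing $\PP^r$ by the span of $X$ preserves the hypothesis, and the statement is clear for $e\le1$. We may thus apply Theorem~\ref{thm:trisecant}. The union of the lines of $S_3$ is the normal complete intersection $Y\supseteq X$. Consider
\[H^0(\PP^r,\OO_{\PP^r}(2))\lra H^0(Y,\OO_Y(2))\lra H^0(X,\OO_X(2)).\]
The first map is surjective because $Y$ is a complete intersection of positive dimension, and the second is surjective by Proposition~\ref{prop:extension}.
\end{proof}

\end{document}
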